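\documentclass[reqno,12pt,oneside,a4paper]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ber}{\mathbf{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\free}{\mathrm{free}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Integral divisibility of characteristic classes]
{Integral divisibility of characteristic classes of surface bundles}
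\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove Galatius's conjecture that the Miller--Morita--Mumford class
  $\kappa_{p^rs(p-1)-1}$ of a surface bundle vanishes modulo $p^{r+1}$.
  More precisely, we construct additive integral characteristic classes
  $\mu_i$ with $\kappa_i=D_i\mu_i$, where $D_i$ is the largest possible
  integer. The construction also works in the integral Chow ring of
  the moduli stack of curves. We then determine, for every $N$, all
  polynomials in $\kappa_1,\kappa_2,\dots$ which vanish modulo $N$ for
  all surface bundles.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\pi:E\to B$ be a surface bundle: a smooth bundle of closed oriented
surfaces over a CW complex. Write $T$ for the universal line bundle over
$\CP^\infty$, $e$ for its Euler class, and $\CP^\infty_{-1}$ for the Thom
spectrum of $-T$, with Thom class $U\in H^{-2}(\CP^\infty_{-1};\Z)$. The
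vertical tangent bundle $T_\pi E$ is pulled back from $T$, so the
Pontryagin--Thom construction gives a map of spectra
\begin{equation*}
  \alpha=\alpha(E):\Sigma^\infty B_+\to\CP^\infty_{-1}.
\end{equation*}
The Miller--Morita--Mumford classes are
\begin{equation*}
  \kappa_i(E)=\alpha^*(e^{i+1}U)=\pi_!\big(e(T_\pi E)^{i+1}\big)
  \in H^{2i}(B;\Z).
\end{equation*}

Let $\nu_p$ be the $p$-adic valuation, and for $i\geq1$ put
\begin{equation*}
  D_i=\prod_{(p-1)\mid(i+1)}p^{1+\nu_p(i+1)},
\end{equation*}
the product being over primes. Define Bernoulli numbers by
$x/(\mathrm{e}^x-1)=\sum\Ber_nx^n/n!$. Then $D_i=2$ for even $i$, and by
von Staudt's theorem $D_i$ is the denominator of $\Ber_{i+1}/(i+1)$ for
odd $i$. Thus $D_1=12$, $D_3=120$ and $D_5=252$.

\begin{thm}\label{thm:A}
  For every $i\geq1$ there is a characteristic class
  $\mu_i(E)\in H^{2i}(B;\Z)$ of surface bundles such that
  \begin{equation*}
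    \kappa_i(E)=D_i\,\mu_i(E)\in H^{2i}(B;\Z).
  \end{equation*}
  In particular, for every prime $p$ and all $r\geq0$, $s\geq1$,
  \begin{equation}\label{eq:conj}
    \kappa_{p^rs(p-1)-1}(E)=0\in H^*(B;\Z/p^{r+1}).
  \end{equation}
\end{thm}

\begin{thm}\label{thm:B}
  The classes $\mu_i$ can be chosen with the following properties.
  \begin{enumerate}[(i)]
  \item $\mu_i(E\amalg E')=\mu_i(E)+\mu_i(E')$.
  \item Let $F$ and $F'$ be compact oriented surfaces with the same
    boundary. If $E'$ arises from $E$ by replacing a trivial subbundle
    $B\times F$ by $B\times F'$, then $\mu_i(E')=\mu_i(E)$.
  \item Let $E$ and $E'$ be bundles of compact oriented surfaces with
    boundary $B\times S^1$, and let $\hat E$, $\hat E'$ be obtained by
    attaching $B\times D^2$. Then
    $\mu_i(E\cup_{B\times S^1}E')=\mu_i(\hat E)+\mu_i(\hat E')$.
  \end{enumerate}
\end{thm}

Statement \eqref{eq:conj} was conjectured by Galatius \cite{G}; see also
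\cite[Remark 1.3]{GMT}. The case $r=0$, conjectured by Akita \cite{Ak},
is a theorem of Galatius, Madsen and Tillmann \cite{GMT}. In \cite{G},
Toda brackets are used to divide $\kappa_{s(p-1)-1}$ by $p$, to establish
the analogue of Theorem~\ref{thm:B} for the resulting secondary classes,
and to prove the case $r=1$.

Let $\Gamma_\infty$ be the stable mapping class group, and let
$H^*_\free\subset\Q[\kappa_1,\kappa_2,\dots]$ be the quotient of
$H^*(B\Gamma_\infty;\Z)$ by its torsion. By \cite[Theorem 1.1]{GMT},
\begin{equation}\label{eq:GMT}
  \text{$D_i$ is the largest integer dividing $\kappa_i$ in $H^*_\free$.}
\end{equation}
Hence Theorem~\ref{thm:A} is optimal for every $i$, and the difficulty
lies entirely in the torsion. Madsen's integral Riemann--Roch theorem
\cite{M} implies that, locally at $p$, the class $\kappa_i$ is a multiple
of $D_i$ plus a class killed by $p$. He also shows that Akita's
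conjectured Riemann--Roch formula, which would have removed this error
term, is false in general.

Our next result extends Theorem~\ref{thm:A} from the classes $\kappa_i$
to the whole ring that they generate. Let
$\Lambda\subset\Q[\kappa_1,\kappa_2,\dots]$ be the subring generated by
the coefficients of the two power series
\begin{equation*}
  \exp\Big(\sum_{m\geq1}\kappa_m\frac{t^m}{m}\Big),\qquad
  \exp\Big(\sum_{m\geq1}\frac{\Ber_{m+1}}{m+1}\,\kappa_m\frac{t^m}{m}\Big).
\end{equation*}

\begin{thm}\label{thm:C}
  We have $H^*_\free=\Lambda$. For a homogeneous polynomial
  $f\in\Z[\kappa_1,\kappa_2,\dots]$ and an integer $N\geq1$, the
  following are equivalent.
  \begin{enumerate}[(i)]
  \item $f=0\in H^*(B;\Z/N)$ for every surface bundle $E\to B$.
  \item $f$ is divisible by $N$ in $H^*(B\Gamma_\infty;\Z)$.
  \item $f$ is divisible by $N$ modulo torsion, that is,
    $f/N\in\Lambda$.
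  \end{enumerate}
\end{thm}

\begin{cor}\label{cor:D}
  The largest integer dividing the monomial $\prod_i\kappa_i^{k_i}$ in
  $H^*(B\Gamma_\infty;\Z)$ is
  \begin{equation*}
    \prod_iD_i^{k_i}\cdot\prod_{i\ \mathrm{odd}}2^{\nu_2(k_i!)}.
  \end{equation*}
\end{cor}

At odd primes the structure of $H^*_\free$ was found in
\cite[Theorem 1.5]{GMT}. The main content of Theorem~\ref{thm:C} is that
(iii) implies (ii).

Finally, Theorem~\ref{thm:A} has a counterpart for algebraic cycles. For
$i=1$ it recovers the divisibility expressed by Mumford's relation
$\kappa_1=12\lambda$.

\begin{thm}\label{thm:E}
  Let $S$ be a smooth quasi-projective variety over a field of
  characteristic zero, and let $\pi:C\to S$ be a smooth projective
  morphism of relative dimension one. Then
  $\kappa_i=\pi_*(c_1(T_\pi)^{i+1})$ is divisible by $D_i$ in the
  integral Chow group $\CH^i(S)$, for all $i\geq1$. The same holds in
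  $\CH^i(\mathcal{M}_g)$, where $\mathcal{M}_g$ is the moduli stack of
  smooth curves of genus $g\geq2$ over that field.
\end{thm}

We obtain $\mu_i(E)$ by applying an unstable operation to the complex
cobordism class $[E]\in\MU^{-2}(B)$. That the $\kappa$-classes arise from
$[E]$ by stable operations is pointed out by Randal-Williams
\cite[Lemma 2.10]{ORW}. In Section~\ref{sec:op} we use the work of Ravenel
and Wilson to reduce the division of such operations to algebra, and in
Section~\ref{sec:div} we solve the algebraic problem. The Madsen--Weiss
theorem is not needed for Theorems~\ref{thm:A}, \ref{thm:B} and
\ref{thm:E}.

\section{Cobordism operations}\label{sec:op}

We use the following standard facts; see \cite[Part II]{Ad}. The ring
$M=H_*(\MU;\Z)$ is polynomial on classes $b_i\in H_{2i}(\MU)$, $i\geq1$.
Throughout, \emph{weight} means half the degree, and $M_n=H_{2n}(\MU;\Z)$.
Put $b_0=1$ and
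\begin{equation*}
  b(x)=\sum_{i\geq0}b_ix^{i+1},\qquad
  \frac{x}{b(x)}=\sum_{n\geq0}\beta_nx^n.
\end{equation*}
The Hurewicz map identifies $\pi_*\MU$ with the subring $L\subset M$
generated by the coefficients of the formal group law
$b(b^{-1}(x)+b^{-1}(x'))$.

A homomorphism $\theta:M_n\to\Z$ is an element of $H^{2n}(\MU;\Z)$, and so
defines a stable operation $\theta:\MU^*(-)\to H^{*+2n}(-;\Z)$. Let
$U^{\MU}\in\MU^{-2}(\CP^\infty_{-1})$ be the cobordism Thom class, and put
$[E]=\alpha^*U^{\MU}\in\MU^{-2}(B)$.

\begin{lem}\label{lem:theta}
  For $n\geq1$ and $\theta:M_n\to\Z$ we have
  $\theta(U^{\MU})=\theta(\beta_n)e^nU$, and hence
  $\theta[E]=\theta(\beta_n)\,\kappa_{n-1}(E)$ in $H^{2n-2}(B;\Z)$.
\end{lem}
\begin{proof}
  The ring map $\MU\to H\Z\wedge\MU$ takes the cobordism Thom class of $T$
  to $b(e)/e$ times the ordinary Thom class. It therefore takes $U^{\MU}$
  to $(e/b(e))U=\sum\beta_ne^nU$. Apply $\theta$ to the coefficients.
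\end{proof}

\begin{defn}
  Let $Q\subset M[u]$ be the subring generated by $L$ and by the
  coefficients $u,\ b_1u^2,\ b_2u^3,\dots$ of $b(ux)$. For $n\geq1$ put
  \begin{equation*}
    J_n=\{z\in M_n\mid zu^{n-1}\in Q\}.
  \end{equation*}
\end{defn}

Let $W_d$ be the space representing $\MU^{2d}$. Addition and multiplication
in cobordism induce products $*$ and $\circ$ on the groups $H_*(W_d;\Z)$,
$d\in\Z$. An element $a\in\pi_{-2d}\MU$ gives a class $[a]\in H_0(W_d)$.
The orientation $\CP^\infty\to W_1$ carries the standard generator of
$H_{2i}(\CP^\infty)$ to a class $h_i\in H_{2i}(W_1)$.

\begin{thm}[Wilson \cite{W}, Ravenel--Wilson \cite{RW}]\label{thm:RW}
  The groups $H_*(W_d;\Z)$, $d\in\Z$, are free abelian and concentrated in
  even degrees. They are generated by the classes $[a]$ and $h_i$ under
  linear combinations and the products $*$ and $\circ$.
\end{thm}

\begin{cor}\label{cor:divide}
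  Let $n\geq2$ and $D\geq1$, and suppose that $\theta:M_n\to\Z$ satisfies
  $\theta(J_n)\subset D\Z$. Then there is a natural additive operation
  $\mu:\MU^{-2}(B)\to H^{2n-2}(B;\Z)$ on CW complexes with $D\mu=\theta$.
\end{cor}
\begin{proof}
  Let $\sigma:H_{2m}(W_d)\to M_{m-d}$ be the stabilisation map, and let
  $\epsilon$ be the augmentation. Then $\sigma[a]=a$, $\sigma(h_0)=0$,
  $\sigma(h_i)=b_{i-1}$ for $i\geq1$, and
  \begin{equation*}
    \sigma(z\circ z')=\sigma(z)\sigma(z'),\qquad
    \sigma(z*z')=\sigma(z)\epsilon(z')+\epsilon(z)\sigma(z').
  \end{equation*}
  By Theorem~\ref{thm:RW} it follows that $\sigma(z)u^m\in Q$ for all
  $z\in H_{2m}(W_d)$. In particular $\sigma$ maps $H_{2n-2}(W_{-1})$ into
  $J_n$.

  On $\MU^{-2}$, the operation $\theta$ is represented by the class
  \begin{equation*}
    \theta\circ\sigma\in\mathrm{Hom}(H_{2n-2}(W_{-1}),\Z)
    =H^{2n-2}(W_{-1};\Z).
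  \end{equation*}
  By hypothesis this class equals $D\mu$ for a unique $\mu$. Since $\theta$
  is additive and $H^*(W_{-1}\times W_{-1};\Z)$ is torsion free, $\mu$ is
  additive.
\end{proof}

\section{Construction and properties of the divided classes}\label{sec:div}

Fix a prime $p$. Theorem~\ref{thm:A} will follow from the next proposition.

\begin{prop}\label{prop:main}
  Let $n=p^rs(p-1)$ with $r\geq0$ and $s\geq1$. Then
  \begin{equation*}
    p^r\beta_n\notin J_n+p^{r+1}M_n.
  \end{equation*}
\end{prop}

We prove this in an associated graded ring, which we first study on its
own. Let $P=\F_p[w_0,w_1,\dots,y_0,y_1,\dots]$, and put
\begin{equation*}
  \rho_k=\sum_{i=0}^kw_i\,y_{k-i}^{p^i}\quad(k\geq0),\qquad
  A=P/(\rho_1,\rho_2,\dots).
\end{equation*}
The relation $\rho_0=w_0y_0$ is not imposed in $A$. The $\rho_k$ are the
leading terms of the main relations of \cite{RW}, and the shift in
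Lemma~\ref{lem:shift} below is modelled on the Verschiebung of the Hopf ring
studied there.

\begin{lem}\label{lem:regular}
  Neither $w_0$ nor $y_0$ is a zero divisor in $A$.
\end{lem}
\begin{proof}
  Grade $P_k=\F_p[w_0,\dots,w_k,y_0,\dots,y_k]$ by $|w_i|=1$ and
  $|y_j|=p^j$, so that $\rho_0,\dots,\rho_k$ are homogeneous. Consider a
  common zero of these polynomials over $\overline\F_p$. Let $a$ be the
  least index with $w_a\neq0$ and $c$ the least index with $y_c\neq0$,
  taking the value $k+1$ if there is none. If $a+c\leq k$, then
  $\rho_{a+c}=w_ay_c^{p^a}\neq0$. Hence $a+c\geq k+1$, and the zero set lies
  in a finite union of linear subspaces of codimension $k+1$.

  As $P_k$ is Cohen--Macaulay, $\rho_0,\dots,\rho_k$ is a regular sequence
  in any order. So $\rho_0=w_0y_0$ is not a zero divisor in
  $P_k/(\rho_1,\dots,\rho_k)$. Now take the colimit over $k$.
\end{proof}

Let $\ell_1,\ell_2,\dots$ be indeterminates, $\ell_i$ of weight $p^i-1$. Put
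$\ell_0=1$ and $\ell(x)=\sum\ell_ix^{p^i}$. Over $\F_p$ the composition
inverse of $\ell(x)$ has the form $\xi(x)=\sum\xi_jx^{p^j}$, where $\xi_0=1$
and $\xi_1,\xi_2,\dots$ is another set of polynomial generators of
$\F_p[\ell_1,\ell_2,\dots]$. Write $x/\xi(x)=\sum\bar\beta_nx^n$. The identity
$\ell(\xi(x))=x$ shows that there is a ring homomorphism
\begin{equation*}
  \varphi:A\to\F_p[t,u,\ell_1,\ell_2,\dots],\qquad
  \varphi(w_i)=t\ell_i,\quad\varphi(y_j)=\xi_ju^{p^j}.
\end{equation*}

\begin{lem}\label{lem:inj}
  The homomorphism $\varphi$ is injective.
\end{lem}
\begin{proof}
  By Lemma~\ref{lem:regular} we may invert $y_0$ and its image $u$. The
  relation $\rho_k$ then eliminates $w_k$, so
  $A[y_0^{-1}]=\F_p[w_0,y_0^{\pm1},y_1,y_2,\dots]$. The images
  $t,u,\xi_1u^p,\xi_2u^{p^2},\dots$ of these generators are algebraically
  independent.
\end{proof}

\begin{lem}\label{lem:shift}
  If $n=p^rs(p-1)$ with $r\geq0$ and $s\geq1$, then
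  $t^r\bar\beta_nu^{n-1}\notin\varphi(A)$.
\end{lem}
\begin{proof}
  Put $y(x)=\sum y_jx^{p^j}$ and define $\gamma_m\in P$ by
  \begin{equation*}
    \sum_{m\geq0}\gamma_mx^m=\sum_{i\geq0}w_i\,y(x)^{p^i-1}.
  \end{equation*}
  Under $\varphi$ the right side becomes
  $t\,\ell(\xi(ux))/\xi(ux)=t\,ux/\xi(ux)$. Thus
  $\varphi(\gamma_m)=t\bar\beta_mu^m$. Since $\varphi(w_0y_0)=tu$ and
  $\varphi$ is injective, the assertion is equivalent to
  \begin{equation}\label{eq:gamma}
    w_0^r\gamma_n\notin w_0y_0A.
  \end{equation}
  We use induction on $r$.

  Let $r=0$. If $\bar\beta_nu^{n-1}$ lies in $\varphi(A)$, then setting $t=0$
  shows that it is a polynomial in the elements $\xi_ju^{p^j}$. In a monomial
  in these elements the exponent of $u$ is at least the weight of the
  coefficient. Since $\bar\beta_n$ has weight $n$, we get $\bar\beta_n=0$.
  This is false: specialising $\xi(x)$ to $x+x^p$ sends
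  $\bar\beta_{s(p-1)}$ to $(-1)^s$.

  For the inductive step, consider the ring isomorphism
  \begin{equation*}
    \delta:P\to P/(y_0),\qquad\delta(w_i)=w_i,\quad\delta(y_j)=y_{j+1}.
  \end{equation*}
  It sends $\rho_k$ to $\rho_{k+1}$ for every $k\geq0$, and therefore induces
  an isomorphism
  \begin{equation*}
    A/(w_0y_0)=P/(\rho_0,\rho_1,\dots)\ \cong\
    P/(y_0,\rho_1,\rho_2,\dots)=A/(y_0).
  \end{equation*}
  Modulo $y_0$ we have $y(x)=(\delta y)(x^p)$, so
  $\delta(\gamma_m)=\gamma_{pm}$. Consequently
  \begin{equation*}
    w_0^r\gamma_n\in w_0y_0A
    \iff w_0^r\gamma_{pn}\in y_0A
    \iff w_0^{r+1}\gamma_{pn}\in w_0y_0A,
  \end{equation*}
  where the second equivalence holds because $w_0$ is not a zero divisor.
  So \eqref{eq:gamma} for $(r,n)$ implies \eqref{eq:gamma} for $(r+1,pn)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
  We pass to $p$-typical formal group laws, for which see
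  \cite[Appendix A2]{Rav}. Let $M'=\Zp[\ell_1,\ell_2,\dots]$, and let $G$ be
  the formal group law over $M'$ with logarithm $\ell(x)$. Its coefficients
  lie in $V=\Zp[v_1,v_2,\dots]\subset M'$, where the Araki generators are
  defined by
  \begin{equation*}
    v_0=p,\qquad p\ell_k=\sum_{i=0}^k\ell_i\,v_{k-i}^{p^i}.
  \end{equation*}
  By induction $v_k\equiv p\ell_k\pmod{p^2M'}$. The $p$-series $[p](x)$ of
  $G$ is the formal sum of the terms $v_ix^{p^i}$, $i\geq0$. So for the ideal
  $I=(v_0,v_1,\dots)\subset V$ we have
  \begin{equation}\label{eq:araki}
    G(x,x')\equiv x+x'\pmod I,\qquad
    [p](x)\equiv\sum_{i\geq0}v_ix^{p^i}\pmod{I^2}.
  \end{equation}

  Let $Q'\subset M'[u]$ be the subring generated by $V$ and the coefficients
  of $Y(x)=\ell^{-1}(ux)=\sum_{i\geq1}Y_ix^i$. The ring map $M\to M'$ sending
  $b(x)$ to $\ell^{-1}(x)$ carries $L$ into $V$, and hence $Q$ into $Q'$. It
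  sends $\beta_n$ to a lift $\beta_n'$ of $\bar\beta_n$.

  Filter $Q'$ by the ideals $I^jQ'$ and $M'[u]$ by the ideals $p^jM'[u]$.
  Since $I\subset pM'$, the inclusion induces a map
  \begin{equation}\label{eq:gr}
    \gr Q'\to\gr M'[u]=\F_p[t,u,\ell_1,\ell_2,\dots],
  \end{equation}
  where $t$ is the class of $p$ in filtration one. We claim that
  \eqref{eq:gr} is injective with image $\varphi(A)$.

  From $Y(x+x')=G(Y(x),Y(x'))$ and \eqref{eq:araki} we see that $Y(x)$ is an
  additive power series over the $\F_p$-algebra $Q'/IQ'$. So $Y_i\in IQ'$
  unless $i$ is a power of $p$. It follows that the ring map $P\to\gr Q'$
  which sends $w_i$ to $v_i\in\gr^1Q'$ and $y_j$ to $Y_{p^j}\in\gr^0Q'$ is
  surjective. Next reduce the identity $Y(px)=[p](Y(x))$ modulo $I^2Q'$. By
  \eqref{eq:araki} it becomes
  \begin{equation*}
    pux\equiv\sum_{i,j\geq0}v_i\,(Y_{p^j})^{p^i}x^{p^{i+j}}.
  \end{equation*}
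  Thus $\rho_k$ maps to zero for $k\geq1$, and we have a surjection
  $A\to\gr Q'$. Its composition with \eqref{eq:gr} is $\varphi$, because
  $v_k\equiv p\ell_k\pmod{p^2}$. The claim now follows from
  Lemma~\ref{lem:inj}.

  Suppose that $p^r\beta_n\in J_n+p^{r+1}M_n$. Then there is $q\in Q'$ with
  \begin{equation*}
    q\equiv p^r\beta_n'u^{n-1}\pmod{p^{r+1}M'[u]}.
  \end{equation*}
  Injectivity of \eqref{eq:gr} in filtrations $0,\dots,r-1$ gives
  $q\in I^rQ'$. The class of $q$ in $\gr^rQ'$ maps to
  $t^r\bar\beta_nu^{n-1}$, which therefore lies in $\varphi(A)$. This
  contradicts Lemma~\ref{lem:shift}.
\end{proof}

\begin{cor}\label{cor:theta}
  For every $n\geq2$ there is a homomorphism $\theta_n:M_n\to\Z$ with
  $\theta_n(\beta_n)=1$ and $\theta_n(J_n)\subset D_{n-1}\Z$.
\end{cor}
\begin{proof}
  Let $p$ be a prime with $(p-1)\mid n$, and let $r=\nu_p(n)$. By
  Proposition~\ref{prop:main}, $\beta_n$ has order exactly $p^{r+1}$ in
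  $M_n/(J_n+p^{r+1}M_n)$. Since $\Z/p^{r+1}$ is injective as a module over
  itself, there is a homomorphism $M_n/J_n\to\Z/p^{r+1}$ sending $\beta_n$
  to $1$. Taken together, these give a homomorphism $M_n/J_n\to\Z/D_{n-1}$
  sending $\beta_n$ to $1$. Modulo decomposables $\beta_n=-b_n$, so $\beta_n$
  belongs to a basis of $M_n$. Hence there is a lift $\theta_n:M_n\to\Z$ with
  $\theta_n(\beta_n)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
  Fix a choice of $\theta_{i+1}$. Corollary~\ref{cor:divide} gives an additive
  operation $\mu_i:\MU^{-2}(-)\to H^{2i}(-;\Z)$ with $D_i\mu_i=\theta_{i+1}$.
  Define $\mu_i(E)=\mu_i[E]$. By Lemma~\ref{lem:theta},
  \begin{equation*}
    D_i\,\mu_i(E)=\theta_{i+1}[E]=\kappa_i(E).
  \end{equation*}
  This implies \eqref{eq:conj} in positive degrees. In degree zero,
  \eqref{eq:conj} says that a closed oriented surface has even Euler
  characteristic.
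\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  Part (i) holds because $[E\amalg E']=[E]+[E']$ and the operation $\mu_i$ is
  additive.

  For (ii), write $E=E_0\cup(B\times F)$ and $E'=E_0\cup(B\times F')$. Embed
  $E_0$ fibrewise in $(-\infty,0]\times\R^\infty$, and embed $F$ and $F'$ in
  $[0,\infty)\times\R^\infty$, all extending one fixed embedding of
  $\partial F$ in $\{0\}\times\R^\infty$. The Pontryagin--Thom construction
  turns $E_0$ into a family of paths in $\Omega^{\infty-1}\CP^\infty_{-1}$ from
  the base point to the point given by $\partial F$. It turns each of $F$ and
  $F'$ into a single path back. Concatenation gives $\alpha(E)$ and
  $\alpha(E')$, so these differ by a constant family of loops. Hence
  $[E']-[E]$ is pulled back from a point, and $\mu_i$ vanishes on it since
  $i>0$.

  For (iii), apply (ii) to $\hat E\amalg\hat E'$, with $F$ a pair of discs and
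  $F'$ an annulus, and then use (i).
\end{proof}

\section{A variant for Chow groups}

Here the base field has characteristic zero and varieties are smooth and
quasi-projective. Let $\Omega^*$ be algebraic cobordism \cite{LM}. Its
coefficient ring is $L$, and $\Omega^*((\mathbb{P}^\infty)^l)$ is the graded
power series ring over $L$ on the first Chern classes $z_1,\dots,z_l$ of the
bundles $\mathcal{O}(1)$. The following result takes the place of
Theorem~\ref{thm:RW}.

\begin{thm}[Vishik {\cite[Theorem 1.1]{V}}]\label{thm:vishik}
  Restriction gives a bijection from the natural additive operations
  $\Omega^d\to\CH^m$ to the families of homomorphisms
  $\Omega^d((\mathbb{P}^\infty)^l)\to\CH^m((\mathbb{P}^\infty)^l)$, $l\geq0$,
  which commute with pullback along permutations of the factors, partial
  diagonals, partial Segre embeddings, partial point inclusions and partial
  projections.
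\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
  The total Landweber--Novikov operation \cite[Example 4.1.25]{LM}, followed
  by $\Omega^*\to\CH^*$, is a multiplicative operation
  $h:\Omega^*\to\CH^*\otimes M$. It is the inclusion $L\subset M$ on
  coefficients. It sends the first Chern class of a line bundle to $b(x)$,
  where $x$ is the first Chern class in $\CH^1$. On $[C]\in\Omega^{-1}(S)$ it
  is given by
  \begin{equation*}
    h[C]=\pi_*\Big(\frac{c_1(T_\pi)}{b(c_1(T_\pi))}\Big)
    =\sum_{n\geq1}\kappa_{n-1}\otimes\beta_n.
  \end{equation*}
  Let $n=i+1$, and let $\Theta:\Omega^{-1}\to\CH^i$ be the component of $h$ in
  $\CH^i\otimes M_n$ followed by $\theta_n$. Then $\Theta[C]=\kappa_i$.

  On $(\mathbb{P}^\infty)^l$, the operation $h$ substitutes $b(x_j)$ for $z_j$.
  Since $b(ux_j)$ has coefficients in $Q$, the coefficient in $h(z)$ of a
  monomial of degree $i$ in the $x_j$ belongs to $J_n$, for every
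  $z\in\Omega^{-1}((\mathbb{P}^\infty)^l)$. So $\Theta$ is divisible by $D_i$
  on these spaces. Their Chow groups are torsion free, so $\Theta/D_i$ commutes
  with the pullbacks in Theorem~\ref{thm:vishik}. It therefore extends to an
  additive operation $\mu$, and $D_i\mu=\Theta$ by uniqueness. Thus
  $\kappa_i=D_i\,\mu[C]$.

  By \cite{EG}, $\CH^i(\mathcal{M}_g)=\CH^i(S)$, where $S$ is an open substack
  of a vector bundle over $\mathcal{M}_g$, having trivial stabilisers and
  complement of codimension greater than $i$. This $S$ is smooth. It is
  quasi-projective, since it is open in the coarse space of the vector bundle,
  which is affine over the coarse moduli space of curves. So the first part
  applies to the universal curve over $S$.
\end{proof}

\section{Polynomials in the $\kappa$-classes}

It remains to prove Theorem~\ref{thm:C} and Corollary~\ref{cor:D}. Let $X$ be
the base point component of $\Omega^\infty\CP^\infty_{-1}$. The evaluation map
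$\alpha:\Sigma^\infty X_+\to\CP^\infty_{-1}$ defines primitive classes
$\kappa_m=D_m\mu_m\in H^{2m}(X;\Z)$, $m\geq1$, as above. They are universal:
for a surface bundle over a connected base $B$, subtracting a constant from
$\alpha(E)$ gives a map $B\to X$ which pulls $\kappa_m$ back to $\kappa_m(E)$.
By the Madsen--Weiss theorem \cite{MW}, there is an isomorphism
$H^*(X;\Z)\cong H^*(B\Gamma_\infty;\Z)$ preserving the $\kappa_m$. Together
with Harer stability this gives the equivalence of (i) and (ii) in
Theorem~\ref{thm:C}.

Let $\tr:\Sigma^\infty X_+\to\Sigma^\infty\CP^\infty_+$ be $\alpha$ followed
by the map induced by the zero section of $T$, so that $\tr^*(e^m)=\kappa_m$.
Orient complex $K$-theory so that $T$ has Euler class $T-1$, and put
$\eta=\alpha^*U^K\in K(X)$, where $U^K$ is the Thom class of $-T$. We write
$s_m$ for the $m$th Newton polynomial, and also for the additive
characteristic class obtained by evaluating it on Chern classes.

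The following lemma is a stable form of known facts about finite coverings,
cf.\ \cite{FM}.

\begin{lem}\label{lem:cover}
  \begin{enumerate}[(i)]
  \item There are classes $c_i\in H^{2i}(X;\Z)$ such that
    $\kappa_m=s_m(c_1,\dots,c_m)$ for all $m\geq1$.
  \item For $a\geq0$ and $m\geq1$, the class
    $s_m(\tr^*T^a)-\tr^*s_m(T^a)\in H^{2m}(X;\Zp)$ is killed by $p$.
  \end{enumerate}
\end{lem}
\begin{proof}
  We may replace $X$ by the universal example
  $Z=\Omega^\infty_0\Sigma^\infty\CP^\infty_+$. The space
  $Z_j=E\Sigma_j\times_{\Sigma_j}(\CP^\infty)^j$ carries a $j$-fold covering
  whose total space maps to $\CP^\infty$. The transfer of this covering, minus
  a constant, defines a map $Z_j\to Z$. These maps are compatible as $j$ grows.
  By the Barratt--Priddy--Quillen--Segal theorem they are homology
  isomorphisms in a range of degrees tending to infinity with $j$; see
  \cite{Se,KP}. So it suffices to treat the transfer $g_!$ of a finite covering
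  $g:\tilde Y\to Y$, provided the $c_i$ are natural and are unchanged on adding
  a trivial sheet with trivial line bundle.

  (i) Let $x\in H^2(\tilde Y;\Z)$. Over the space of $i$-element subsets $F$
  of fibres of $g$ there is a tautological $i$-fold covering. Let $x_F$, of
  degree $2i$, be the multiplicative transfer of $x$ along it \cite{Ev,FM}.
  This construction is natural, satisfies $x_{F\amalg F'}=x_Fx_{F'}$, and gives
  $x$ when $i=1$. Let $c_i$ be the additive transfer of $x_F$ to $Y$. Adding a
  trivial sheet on which $x=0$ does not change $c_i$.

  Let $d_{i,k}$ be the transfer to $Y$ of $x_Fx_y^k$ from the space of pairs
  $(F,y)$ in a common fibre, with $|F|=i$ and $y\notin F$. Separating the cases
  $y\notin F$ and $y\in F$ gives
  \begin{equation*}
    c_i\cdot g_!(x^k)=d_{i,k}+d_{i-1,k+1}\qquad(i,k\geq1).
  \end{equation*}
  Also $d_{m-1,1}=mc_m$ and $d_{0,m}=g_!(x^m)$. The alternating sum telescopes
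  to Newton's identity $mc_m=\sum_{k=1}^m(-1)^{k-1}c_{m-k}\,g_!(x^k)$, where
  $c_0=1$. Hence $g_!(x^m)=s_m(c_1,\dots,c_m)$.

  (ii) For $z\in K(\tilde Y)$ put $\Delta_g(z)=s_m(g_!z)-g_!s_m(z)$. Pullback
  along a covering of degree prime to $p$ is injective on $H^*(-;\Zp)$, so we
  may assume that the monodromy group of $g$ is a $p$-group. By additivity we
  may also assume that $\tilde Y$ is connected. Then $g$ is a composite of
  regular $p$-fold coverings. Since
  $\Delta_{gg'}(z)=\Delta_g(g'_!z)+g_!\Delta_{g'}(z)$, it is enough to treat one
  such covering. In that case $g^*g_!$ is the sum over the deck transformations
  in both theories. So $g^*\Delta_g(z)=0$, and
  $p\Delta_g(z)=g_!g^*\Delta_g(z)=0$.
\end{proof}

From now on fix $p$, and let $\HH=H^{2*}(X;\Zp)$. Its quotient by torsion is
$\bar\HH=H^*_\free\otimes\Zp$. Call $m\geq1$ \emph{special} if $m$ is odd and
$(p-1)\mid(m+1)$. For special $m$, the number
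$\varepsilon_m=D_m\Ber_{m+1}/(m+1)$ is a unit in $\Zp$, and we put
\begin{equation*}
  \tau_m=\mu_m-\varepsilon_m^{-1}s_m(\eta)\in\HH.
\end{equation*}
The next lemma is a version of Madsen's Riemann--Roch theorem \cite{M}, and
the use of Adams operations in its proof follows his.

\begin{lem}\label{lem:RR}
  For all $m\geq1$ we have $s_m(\eta)=\frac{\Ber_{m+1}}{m+1}\kappa_m$ in
  rational cohomology. In $\HH$ the following hold.
  \begin{enumerate}[(i)]
  \item If $p$ is odd and $m$ is special, then $pD_m\tau_m=0$.
  \item If $p=2$, then $4D_m\tau_m=0$ for odd $m$, and $4s_m(\eta)=0$ for even
    $m\geq2$.
  \item If $l\geq2$ and $m_1,\dots,m_l$ are special, then
    \begin{equation*}
      \kappa_{m_1}\cdots\kappa_{m_l}
      =\prod_{j=1}^lD_{m_j}\varepsilon_{m_j}^{-1}s_{m_j}(\eta).
    \end{equation*}
  \end{enumerate}
\end{lem}
\begin{proof}
  As $X$ has finite type, we may work on a finite skeleton, and replace
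  $\CP^\infty$ by a projective space of large finite dimension. Let $k>1$ be
  prime to $p$. In $p$-local $K$-theory we have
  $\psi^kU^K=(1+T+\dots+T^{k-1})^{-1}U^K$. Hence
  \begin{equation*}
    k\psi^k\eta-\eta=\alpha^*\big((T-1)z\,U^K\big)=\tr^*z,\qquad
    z=\frac{k}{T^k-1}-\frac1{T-1}\in\Zp[[T-1]].
  \end{equation*}
  On the finite projective space, $z$ is a $\Zp$-linear combination of powers
  of $T$. Put $n=m+1$. The Chern character shows that
  $s_m(z)=(k^n-1)(\Ber_n/n)e^m$; in particular this coefficient lies in $\Zp$.
  Since $s_m\psi^k=k^ms_m$, Lemma~\ref{lem:cover}(ii) gives
  \begin{equation*}
    p(k^n-1)\,s_m(\eta)=p\,\frac{(k^n-1)\Ber_n}{n}\,\kappa_m\in\HH.
  \end{equation*}
  This proves the rational statement. For special $m$ we substitute
  $\kappa_m=D_m\mu_m$ and get $p(k^n-1)\tau_m=0$.

  For odd $p$, let $k$ be a primitive root modulo $p^2$. Then
  $\nu_p(k^n-1)=\nu_p(D_m)$, which proves (i). For $p=2$ take $k=3$. If $n$ is
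  even, then $\nu_2(3^n-1)=\nu_2(D_m)+1$. If $n\geq3$ is odd, then
  $\nu_2(3^n-1)=1$ and $\Ber_n=0$. This proves (ii).

  For special $m'$, the number $D_{m'}$ is divisible by $p$, and by $4$ if
  $p=2$. So $D_mD_{m'}\tau_m=0$ whenever $m$ and $m'$ are special. Now (iii)
  follows by multiplying the identities
  $\kappa_m=D_m(\varepsilon_m^{-1}s_m(\eta)+\tau_m)$.
\end{proof}

We need some facts about Witt vectors; see \cite[\S17]{Haz} and \cite{Hus}. A
sequence $z=(z_0,z_1,\dots)$ in a commutative graded $\Zp$-algebra, with $z_j$
of weight $p^jm$, is a \emph{ghost sequence} if there are \emph{components}
$a_j$ of weight $p^jm$ with
\begin{equation*}
  z_j=a_0^{p^j}+pa_1^{p^{j-1}}+\dots+p^ja_j\qquad(j\geq0).
\end{equation*}
For fixed $m$ the ghost sequences form a group under addition, and by Dwork's
lemma this group contains every sequence $(pa,0,0,\dots)$. In $H^*(BU;\Zp)$ the
sequence $(s_m,s_{pm},s_{p^2m},\dots)$ is a ghost sequence for each $m$ prime to
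$p$. Its components generate a Hopf subalgebra, and $H^*(BU;\Zp)$ is the tensor
product of these subalgebras.

Suppose that each $z_j$ is a nonzero rational multiple of $\kappa_{p^jm}$. The
components of $z$ in $\Q[\kappa_1,\kappa_2,\dots]$ are then unique, and they
generate a polynomial algebra $\mathcal{W}(z)=\Zp[a_0,a_1,\dots]$. Up to grading
this Hopf algebra is one of the factors above. The primitives of $H^*(BU;\F_p)$
are spanned by the Newton classes, so those of $\mathcal{W}(z)/p$ are spanned by
the $z_j$.

\begin{defn}
  Define Hopf subalgebras $S'$ and $S''$ of $\Q[\kappa_1,\kappa_2,\dots]$ as
  follows; in each tensor product $m$ is prime to $p$, and $j\geq0$ indexes the
  sequence. For odd $p$,
  \begin{equation*}
    S'=\bigotimes_{m\text{ not special}}\mathcal{W}\big((\kappa_{p^jm})_j\big),
    \qquad
    S''=\bigotimes_{m\text{ special}}
    \mathcal{W}\Big(\Big(\frac{\Ber_{p^jm+1}}{p^jm+1}\,\kappa_{p^jm}\Big)_j\Big).
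  \end{equation*}
  For $p=2$,
  \begin{equation*}
    S'=\bigotimes_{m\text{ odd}}\mathcal{W}\big((\tfrac12\kappa_{2^{j+1}m})_j\big),
    \qquad
    S''=\bigotimes_{m\text{ odd}}
    \Z_{(2)}\Big[\frac{(\kappa_m/D_m)^k}{k!}\ \Big|\ k\geq1\Big].
  \end{equation*}
  Let $R'\subset S'$ and $R''\subset S''$ be the polynomial rings over $\Zp$ on
  the $\kappa_m$ with $m$ not special and special, respectively.
\end{defn}

For odd $p$, note that $m$ is special if and only if $pm$ is. Thus for every $p$
we have $S'\otimes\Q=R'\otimes\Q$ and $S''\otimes\Q=R''\otimes\Q$. Let
$\ev:R'\otimes R''\to\HH$ be the ring map which evaluates a polynomial on the
classes $\kappa_m\in\HH$.

\begin{prop}\label{prop:extend}
  The ring $S=S'\otimes S''$ is contained in $\Lambda\otimes\Zp$, and $\ev$
  extends to a $\Zp$-linear map $S\to\HH$.
\end{prop}
\begin{proof}
  By Lemmas~\ref{lem:cover}(i) and \ref{lem:RR}, the ring $\Lambda$ is generated
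  by the rational images of the classes $c_i$ and $c_i(\eta)$. For $m$ prime to
  $p$, both $(\kappa_{p^jm})_j$ and $(s_{p^jm}(\eta))_j$ are ghost sequences in
  $\HH$, with components that are polynomials over $\Zp$ in these classes. It
  suffices to extend $\ev$ over $S'$ and $S''$ separately, since we can then
  multiply the two extensions.

  \emph{The case of odd $p$.} The components just described show that
  $S\subset\Lambda\otimes\Zp$. Sending the polynomial generators of $S$ to these
  components defines a ring map $\iota:S\to\HH$. It agrees with $\ev$ on $R'$.
  For special $m$ we have
  \begin{equation*}
    \ev(\kappa_m)=\iota(\kappa_m)+D_m\tau_m,
  \end{equation*}
  and by Lemma~\ref{lem:RR}(iii), $\iota$ and $\ev$ agree on all monomials of
  length at least two in $R''$. So $\iota$ needs a correction only on the part
  $S''_m$ of $S''$ of weight $m$, for $m$ special.

  We claim that there is a linear map $\chi_m:S''_m\to\Zp/(pD_m)$ which sends
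  $\kappa_m/D_m$ to $1$ and kills the monomials of length at least two in $R''$.
  If $p\nmid m$, then $\kappa_m/D_m$ is a unit multiple of one of the polynomial
  generators of $S''$, and we take its coefficient. If $p\mid m$, then
  $\nu_p(pD_m)=2$, and the monomials in question lie in $p^2S''$. Any linear map
  sending $\kappa_m/D_m$ to $1$ will then do. One exists because $\kappa_m/D_m$ is
  nonzero in $S''/p$, being a unit multiple of a power of a generator there.

  By Lemma~\ref{lem:RR}(i), the map $z\mapsto\iota(z)+\chi_m(z)\tau_m$ is well
  defined on $S''_m$. It extends $\ev$.

  \emph{The case $p=2$.} Let $m$ be odd. Since $\kappa_m=2\cdot(D_m/2)\mu_m$, the
  sequence $(\kappa_m,0,0,\dots)$ is a ghost sequence in $\HH$. Subtracting it
  from $(\kappa_{2^jm})_j$ shows that $(0,\kappa_{2m},\kappa_{4m},\dots)$ is one
  too. Its components are polynomials in $\mu_m$ and the $c_i$, so their rational
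  images lie in $\Lambda\otimes\Z_{(2)}$. They satisfy $a_0=0$ and
  \begin{equation*}
    \kappa_{2^{j+1}m}=2\big(a_1^{2^j}+2a_2^{2^{j-1}}+\dots+2^ja_{j+1}\big).
  \end{equation*}
  Hence $S'\subset\Lambda\otimes\Z_{(2)}$, and the classes $a_1,a_2,\dots$ for the
  various $m$ define a ring map $S'\to\HH$ extending $\ev$.

  Now let $a_0',a_1',\dots$ be the components of $(s_{2^jm}(\eta))_j$. Let
  $\mathrm{AH}(t)=\exp(\sum_jt^{2^j}/2^j)\in\Z_{(2)}[[t]]$ be the Artin--Hasse
  series, and define $g_k\in\HH$ by
  $\sum g_kt^k=\prod_j\mathrm{AH}(a_j't^{2^j})$. Logarithmic differentiation gives
  \begin{equation*}
    kg_k=\sum_{2^j\leq k}s_{2^jm}(\eta)\,g_{k-2^j}.
  \end{equation*}
  By Lemma~\ref{lem:RR}(ii) we get $4kg_k=4s_m(\eta)g_{k-1}$, and so
  $4\,k!\,g_k=4s_m(\eta)^k$. Rationally this shows that
  $S''\subset\Lambda\otimes\Z_{(2)}$. Since $4\mid D_m$, it combines with
  Lemma~\ref{lem:RR}(iii) to give
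  \begin{equation*}
    \kappa_m^k=D_m^k\,k!\,\varepsilon_m^{-k}g_k\in\HH\qquad(k\geq2).
  \end{equation*}
  Together with $\kappa_m=D_m\mu_m$, this shows that $\kappa_m^k$ is divisible by
  $D_m^kk!$ in $\HH$ for all $k$. The products
  $\prod_m\kappa_m^{k_m}/(D_m^{k_m}k_m!)$ form a basis of $S''$, so $\ev$ extends
  over $S''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
  The ring $\Lambda$ is generated by images of integral classes, so
  $S\subset\Lambda\otimes\Zp\subset\bar\HH$. Both $S$ and $\bar\HH$ are connected
  graded Hopf algebras, and in each weight they are free $\Zp$-modules of the same
  finite rank.

  In weight $m$, the primitives of $S/p$ are spanned by $\kappa_m/D_m$. For the
  factors $\mathcal{W}(z)$ this follows from the description above, and a divided
  power algebra on one generator has only the multiples of that generator as
  primitives. By \eqref{eq:GMT}, $\kappa_m/D_m$ is nonzero in $\bar\HH/p$. So
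  $S/p\to\bar\HH/p$ is injective on primitives, and hence injective. Comparing
  ranks and using Nakayama's lemma, we get $S=\Lambda\otimes\Zp=\bar\HH$. As $p$
  is arbitrary, $\Lambda=H^*_\free$.

  We have seen that (i) and (ii) are equivalent, and (ii) clearly implies (iii).
  Suppose that $f/N\in\Lambda$. For each $p$, the extension of $\ev$ in
  Proposition~\ref{prop:extend} sends $f/N$ to a class in $H^*(X;\Zp)$ whose $N$th
  multiple is $\ev(f)$. So the class of $f$ in $H^*(X;\Z)/NH^*(X;\Z)$ vanishes
  after localisation at every prime, and is therefore zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
  By Theorem~\ref{thm:C} we may compute in $S=\bar\HH$, one prime at a time. For
  odd $p$, the ring $S/p$ is polynomial and each $\kappa_i/D_i$ is nonzero in it,
  so every product of these elements is nonzero. For $p=2$ the same argument
  applies to the factors with even $i$, which lie in $S'$. The product of the
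  remaining factors is $\prod_{i\text{ odd}}D_i^{k_i}k_i!$ times a basis element
  of $S''$.
\end{proof}

\begin{rem}
  The implication from (iii) to (ii) does not extend to polynomials in the
  $\mu_i$. Indeed, $\mu_1^2$ is divisible by $2$ in $H^*_\free$. On the other
  hand, in large genus $\mu_1=\kappa_1/12$ is the first Chern class of the Hodge
  bundle. In odd genus, the hyperelliptic involution pulls this class back to the
  generator of $H^2(B\Z/2;\Z)$, whose square is nonzero modulo $2$.
\end{rem}

\end{document}
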